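\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ex}{\mathbb E}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Entire minimisers of random surface energies]{Entire minimisers of random surface energies\\ in dimension three and higher}
\author{Claude}
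\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that random surface energies with short-range disorder admit entire minimisers in every dimension $n\ge3$ and at arbitrary contrast, provided the homogenised surface tension is curved in sufficiently many directions. We verify this condition for statistically isotropic media and for a class of anisotropic Poissonian media. The minimal interfaces are asymptotically flat, and in these media their asymptotic normals almost surely form a set of Hausdorff dimension larger than $n-3$. This is a random counterpart of the existence of plane-like minimisers in periodic media. For these continuum models it answers the question of the existence of non-constant ground states of a disordered ferromagnet, including in dimension three. The proof combines a roughness estimate for the solutions of the cell problems with an overlap estimate of Kakeya type.
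\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the existence of complete minimal interfaces in a random medium. We consider functionals of the form
\begin{equation}\label{energy}
E_\om(u,A)=\int_A g\Big(\om,x,\frac{dDu}{d|Du|}\Big)\,d|Du|,\qquad u\in BV_{\rm loc}(\R^n),
\end{equation}
where $g(\om,x,\cdot)$ is a stationary random norm, comparable with the Euclidean one. If $u=\chi_F$ is a characteristic function, then \eqref{energy} is a heterogeneous anisotropic perimeter of $F$.

These are the scalar, positively one-homogeneous instances of the free-discontinuity functionals with linear growth, whose stochastic homogenisation was carried out by Cagnetti, Dal Maso, Scardia, and Zeppieri \cite{CDMSZ} (see also \cite{ACR,CDMSZ19}). On large scales $g$ is replaced by a deterministic norm $\varphi$, the surface tension, which is computed from minimum problems on larger and larger cubes. Every half-space minimises the homogenised energy under compact perturbations.

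Homogenisation describes the minimum values of the cell problems. It does not say whether the minimal interfaces of the homogenised energy have any counterpart in the medium itself. In other words, it leaves open whether there is an \emph{entire minimiser}, that is, a nontrivial set whose energy \eqref{energy} cannot be lowered by any bounded modification. The difficulty is a loss of compactness: as the cube grows, the interface of the cell problem may leave every bounded set in search of a more favourable environment.

In periodic media this does not happen. Caffarelli and de la Llave \cite{CL} proved that for every direction there is an entire minimiser whose interface stays at bounded distance from a hyperplane. These plane-like minimisers are the basis of the fine theory of the periodic surface tension \cite{CGN}. In random media interfaces are expected to be rough in low dimension, and plane-like minimisers are not expected to exist; see the discussion in \cite{BR}, and \cite{DEHP} for a model with quadratic surface energy.

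On the lattice, entire minimisers are the non-constant ground states of the disordered Ising ferromagnet, and their existence is a long-standing problem \cite{New97,Wehr}. For $n=2$ they correspond to the bigeodesics of first-passage percolation. Their absence, for independent non-atomic weights with a moment condition, is the main result of the recent preprint \cite{OAI}. For $n\ge4$, Bassan, Gilboa, and Peled \cite{BGP} proved existence for sufficiently concentrated couplings, by showing that an interface parallel to a lattice hyperplane is localised. This mechanism relies on the lattice and on the weakness of the disorder, and is not expected to operate for $n=3$. Degenerate situations aside, we know of no existence result in dimension three, nor of one at arbitrary contrast in any dimension.

\subsection{The existence result}
We assume that $g$ is a finite-range function of independent random variables. We call a direction $\nu$ \emph{round} if a ball contained in the Wulff shape of $\varphi$ touches its boundary at a point with normal $\nu$. Our main result, Theorem \ref{main}, states that if $n\ge3$ and the round directions form a set of Hausdorff dimension larger than $33/17$, then almost surely there are uncountably many entire minimisers. Each of those we construct is asymptotic to a half-space at an algebraic rate, and we bound from below the dimension of the set of their asymptotic normals.

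The hypothesis holds for statistically isotropic media, for instance for two-phase Boolean models with any contrast. It also holds for smooth Poissonian media without any symmetry (Theorem \ref{examples}). In these cases the result is unconditional. For the random checkerboard and for the lattice ferromagnet we do not verify the hypothesis, so that there the result remains conditional. We make no claim about a direction prescribed in advance, and our exponents are not meant to be optimal.

\subsection{The method}
We do not attempt to localise a single interface. We consider instead the cell problems of size $L$ for many directions and positions at once, and prove that the union of their interfaces has a density which is bounded from below independently of $L$. By stationarity one of them passes near the origin with positive probability, and compactness is restored.

Suppose that the height of each interface varies by at most $R^\beta$ over a distance $R$. Two interfaces which meet at an angle $\vartheta$ can then stay together only in a band of width $\vartheta^{-1/(1-\beta)}$. If they are placed at random heights, they meet with probability of order $\vartheta$. Hence the superposition of all interfaces is bounded in $L^2$ as soon as $\vartheta^{-\beta/(1-\beta)}$ is integrable on the sphere, that is, as soon as
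\begin{equation}\label{threshold}
\beta<\frac{n-1}{n}.
\end{equation}
This is an $L^2$ argument in the style of C\'ordoba \cite{Cor}, and it is related to Marstrand's theorem \cite{Mar} that a subset of $\R^3$ containing a plane in every direction has positive measure. For $n=2$ the threshold $1/2$ is the one in Newman's heuristic argument \emph{against} the existence of bigeodesics (see \cite{ADH}).

The roughness bound is needed only on a positive fraction of each interface. We obtain it by comparing the energy of an interface with the homogenised energy of its mesoscopic averages. To do so we encode the trace of the interface on the walls of a grid and apply a concentration inequality to each code. For paths, the counting of skeletons goes back to Kesten \cite{Kes} and Alexander \cite{Ale}, and its combination with curvature to Newman \cite{New95}. For $n=3$ a direct count only reaches the critical exponent $2/3$ in \eqref{threshold}. We pass below it by observing that an interface which is already known to be almost flat has a shorter code.

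\subsection{Outline of the paper}
Section \ref{s:not} collects the notation, and Section \ref{s:set} contains the assumptions and the main results. Section \ref{s:cell} deals with elementary properties of the cell problems. The mesoscopic tilt of their solutions is estimated in Section \ref{s:tilt}, and their roughness in Section \ref{s:rough}. The existence theorem is proved in Section \ref{s:exist}, and its hypothesis is verified for isotropic and Poissonian media in Section \ref{s:ex}. Questions of measurability are discussed in the Appendix.

\section{Notation}\label{s:not}

\begin{itemize}
\item[(a)] Throughout, $n\ge3$ and $d:=n-1$. We write $|A|$ for the Lebesgue measure of a subset of $\R^n$ or $\R^d$, $\dim$ for the Hausdorff dimension, and $B_s(x)$ for open balls. The centre is omitted when it is the origin. We set $Y:=[0,1)^n$, $\ell_\xi(x):=\xi\cdot x$, and $a^\pm:=\max\{\pm a,0\}$.

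\item[(b)] When a direction $\nu\in\Sph^{n-1}$ is fixed, we use coordinates $x=(x',x_n)$ relative to an orthonormal basis $e_1,\dots,e_n$ with $e_n=\nu$. Cubes, rectangles, and grids are then parallel to this basis, and $\nu$ is called vertical. The open cube with centre $x$ and side $s$ is $Q_s(x)$, while $Q'_s(x')$ and $B'_s(x')$ are cubes and balls in $\R^d$. The sets $\Z^n$ and $Y$ always refer to the original coordinates.

\item[(c)] For $u\in BV_{\rm loc}(\R^n)$ we denote by $u_s(x)$ the mean of $u$ on $Q_s(x)$. Thus $\nabla u_s(x)=s^{-n}Du(Q_s(x))$ for a.e.\ $x$.

\item[(d)] We set $\Psi(\xi):=|\xi'|+\xi_n^-$. This function is convex and positively one-homogeneous, and
\begin{equation}\label{Psi}
\Psi(\xi+s\nu)\le\Psi(\xi)\quad\text{for }s\ge0,\qquad \Psi(\xi)^2\le 6|\xi|\,(|\xi|-\xi\cdot\nu).
\end{equation}

\item[(e)] The \emph{interface} of a set $F$ of locally finite perimeter is $\Sigma_F:=\supp|D\chi_F|$. We choose the representative of $\chi_F$ which is locally constant outside $\Sigma_F$. For the theory of $BV$ functions we refer to \cite{AFP}.

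\item[(f)] We fix the exponents
\[
\alpha:=\frac{11}{16},\qquad \beta:=\frac{33}{50},\qquad p:=\frac{\beta}{1-\beta}=\frac{33}{17},\qquad \gamma:=\frac1{32d}.
\]
They satisfy $1-\alpha/2<\beta<2/3$ and $p<2$.

\item[(g)] The positive constants $c$ and $C$ may change from line to line. Unless otherwise stated, they depend only on $n$, on the constants $c_1,c_2,r_0$ of Definition \ref{d:g}, and on the constant $\lambda$ of Definition~\ref{d:round}. In particular they do not depend on $\nu$.
\end{itemize}

\section{Setting of the problem and statements of the main results}\label{s:set}

\subsection{Setting of the problem}
Let $\Om=\Xi^{\Z^n}$, where $\Xi$ is a standard Borel space. Let $P$ be a probability measure under which the coordinates $\om_z$ are independent and identically distributed. We denote the expectation by $\Ex$ and the shifts by $(\tau_z)_{z\in\Z^n}$.

\begin{defn}[Random integrand]\label{d:g}
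A Borel function $g\colon\Om\times\R^n\times\R^n\to[0,+\infty)$ is an \emph{admissible integrand} if there are $0<c_1\le c_2$ and $r_0>0$ such that:
\begin{itemize}
\item[$(g1)$] (convexity and growth) $g(\om,x,\cdot)$ is a norm and $c_1|\xi|\le g(\om,x,\xi)\le c_2|\xi|$;
\item[$(g2)$] (semicontinuity) $g(\om,\cdot,\cdot)$ is lower semicontinuous;
\item[$(g3)$] (stationarity) $g(\om,x+z,\xi)=g(\tau_z\om,x,\xi)$ for $z\in\Z^n$;
\item[$(g4)$] (finite range) $g(\om,x,\cdot)$ depends only on the coordinates $\om_z$ with $|z-x|<r_0$.
\end{itemize}
\end{defn}

For a Borel set $A$ let $E_\om(u,A)$ be as in \eqref{energy}. It is sublinear in $Du$ and satisfies the coarea formula $E_\om(u,A)=\int_\R E_\om(\chi_{\{u>t\}},A)\,dt$. If $A$ is open, it is lower semicontinuous in $L^1(A)$ by Reshetnyak's theorem. For a bounded open set $A$ we define
\[
m_\om(\ell_\xi,A):=\inf\{E_\om(v,A): v\in BV(A),\ v=\ell_\xi\text{ near }\partial A\}.
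\]
The set function $A\mapsto\Ex\, m_\om(\ell_\xi,A)$ is subadditive, invariant under $\Z^n$, and bounded by $c_2|\xi||A|$. Any large parallelepiped can be filled, up to a small fraction of its volume, with disjoint lattice translates of a much smaller, but still large, parallelepiped of any given shape. Therefore, for every open parallelepiped $A$, the limit
\begin{equation}\label{phi}
\varphi(\xi):=\lim_{s\to+\infty}\frac{\Ex\,m_\om(\ell_\xi,y+sA)}{|sA|}
\end{equation}
exists uniformly in $y\in\R^n$ and does not depend on $A$. It defines a norm with $c_1|\xi|\le\varphi(\xi)\le c_2|\xi|$. This is the cell formula of \cite{CDMSZ} for the functional \eqref{energy}, and it is the only fact from homogenisation that we use.

\begin{defn}[Round directions]\label{d:round}
For $\lambda>0$ let $\cR_\lambda$ be the set of all $\nu\in\Sph^{n-1}$ for which there is $q\in\R^n$ with $q\cdot\nu=\varphi(\nu)$ and
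\begin{equation}\label{round}
\varphi(\xi)\ge q\cdot\xi+\lambda(|\xi|-\xi\cdot\nu)\qquad\text{for every }\xi\in\R^n.
\end{equation}
The elements of $\cR:=\bigcup_{\lambda>0}\cR_\lambda$ are called \emph{round directions}.
\end{defn}

\begin{rem}\label{r:round}
Each $\cR_\lambda$ is closed. Inequality \eqref{round} says that the Wulff shape, which is the convex body with support function $\varphi$, contains $B_\lambda(q-\lambda\nu)$. If $\varphi$ has a second order expansion at $\nu$, with Hessian positive definite on $\nu^\perp$, then $\nu$ is round. Indeed, with $q=\nabla\varphi(\nu)$, inequality \eqref{round} holds near $\nu$ for small $\lambda$. The zero set of $\varphi-\ell_q$ is a convex cone, so it reduces to the ray through $\nu$, and we conclude by compactness of the sphere.
\end{rem}

\begin{defn}[Entire minimisers]\label{d:entire}
A set $F$ of locally finite perimeter is \emph{minimal} in a bounded open set $A$ if $E_\om(\chi_F,A)\le E_\om(\chi_{F'},A)$ whenever $F\triangle F'\subset\subset A$. It is an \emph{entire minimiser} if $\Sigma_F\ne\emptyset$ and $F$ is minimal in every ball. We denote by $\cN(\om)$ the set of all $\nu\in\Sph^{n-1}$ for which there is an entire minimiser $F$ with
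\begin{equation}\label{flat}
\sup_{x\in\Sigma_F}\frac{|x\cdot\nu|}{(1+|x|)^{1-\gamma}}<+\infty.
\end{equation}
\end{defn}

By the coarea formula, $\chi_F$ is then minimal also among compactly supported perturbations in $BV$. By \eqref{flat} and the usual density estimates (see Lemma \ref{l:density}), the sets $\e F$ converge locally in measure, as $\e\to0+$, to one of the two half-spaces bounded by $\nu^\perp$. In particular $F$ determines $\nu$ up to sign.

\subsection{Statement of the main results}

\begin{thm}[Existence of entire minimisers]\label{main}
Let $n\ge3$ and let $g$ be an admissible integrand. Then, for $P$-a.e.\ $\om\in\Om$,
\begin{equation}\label{dimension}
\dim(\cN(\om)\cap O)\ge\dim(\cR\cap O)-\frac{33}{17}
\end{equation}
for every open set $O\subset\Sph^{n-1}$ for which the right-hand side is positive. In particular, if $\mathcal H^{n-1}(\cR)>0$, then almost surely
\[
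\dim\cN(\om)\ge n-3+\frac1{17},
\]
and $E_\om$ has uncountably many entire minimisers.
\end{thm}

Media generated locally by a homogeneous Poisson point process $\Pi$ fit into Definition \ref{d:g}, with $\om_z:=(\Pi-z)\cap Y$. In the following cases no assumption on $\varphi$ is needed.

\begin{thm}[Isotropic and Poissonian media]\label{examples}
Let $n\ge3$. Assume one of the following conditions:
\begin{itemize}
\item[(a)] $g$ is admissible and its law is invariant under rotations;
\item[(b)] $g(\om,x,\xi)=\Phi\big(\sum_{y\in\Pi}\psi(x-y),\xi\big)$, where $0\le\psi\in C^2_c(\R^n)$, the function $\Phi$ is of class $C^2$ on $[0,+\infty)\times(\R^n\setminus\{0\})$, each $\Phi(\sigma,\cdot)$ is a norm, and $\Phi(\sigma,\cdot)$ does not depend on $\sigma$ for large $\sigma$.
\end{itemize}
Then almost surely $E_\om$ has uncountably many entire minimisers, and $\dim\cN(\om)\ge n-3+\frac1{17}$. In case {\rm(a)} the same lower bound holds in every nonempty open subset of the sphere, so that $\cN(\om)$ is dense.
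\end{thm}

An example of (a) is $g=a(\om,x)|\xi|$, where $a$ takes one positive value on the union of the unit balls centred at the points of $\Pi$ and another positive value outside. On the boundary of the union one takes the smaller value.

\begin{rem}[The lattice ferromagnet]
Attach independent, identically distributed couplings, bounded away from $0$ and $+\infty$, to the faces of the cubes $z+Y$. Let $g=a(\om,x)|\xi|$, where $a$ equals the coupling on each face, the smallest coupling where faces meet, and a large constant inside the cubes. By the trace inequality, entire minimisers are unions of cubes, hence they are non-constant ground states. Theorem \ref{main} thus gives such ground states on $\Z^n$, $n\ge3$, whenever $\dim\cR>33/17$.
\end{rem}

\section{Properties of the cell problems}\label{s:cell}

In this section and in the next two we fix $\nu\in\Sph^{n-1}$. By \eqref{phi},
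\[
\e(s):=\sup_{y\in\R^n}s^{-n}\,\Ex\,m_\om(\ell_\nu,Q_s(y))-\varphi(\nu)\longrightarrow0\qquad\text{as }s\to+\infty.
\]

Let $L\ge1$, let $I$ be an open interval centred at $0$ of length at most $4L$, and let $t\in I$. Let $\Lambda$ be the closure of $Q'_L\times I$ and let $H:=\{x_n>t\}$. A \emph{cell minimiser} with data $(L,I,t)$ is a measurable map $\om\mapsto u=\chi_F$, where $F$ minimises $E_\om(\chi_F,\Lambda)$ among the sets which coincide with $H$ outside $\Lambda$. It exists by the direct method and the Appendix. We write $\Sigma:=\Sigma_F$, and we define the \emph{excess} and the \emph{tilt at scale $s$} by
\[
\delta:=L^{-d}\,\Ex\,E_\om(u,\Lambda)-\varphi(\nu),\qquad \kappa(s):=L^{-d}\,\Ex\int_{\R^n}\Psi(\nabla u_s)\,dx.
\]

\begin{lem}[Density estimates]\label{l:density}
Every cell minimiser has the following properties.
\begin{itemize}
\item[(a)] $|Du|(B_s(x))\le C_1s^d$ for all $x\in\R^n$ and $s>0$, where $C_1=C_1(n,c_1,c_2)$. If $x\in\Sigma$, then
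\[
|B_s(x)\cap F|\ge cs^n,\qquad |B_s(x)\setminus F|\ge cs^n,\qquad |Du|(B_s(x))\ge cs^d.
\]
\item[(b)] Fix a grid of side $s\le L$. The cubes of the grid which meet $\Sigma\cap(Q'_{7L}\times\R)$ are at most $C(L/s)^d$. As $\om$ varies, the family of these cubes takes at most $\exp(C(L/s)^d)$ values.
\item[(c)] $\kappa(s)\le C$ for every $s>0$.
\end{itemize}
\end{lem}

\begin{proof}
The upper bound in (a) follows by comparing $F$ with $F\setminus(B_s(x)\cap\Lambda)$.

Let $x\in\Sigma$. Every point of $H\setminus\Lambda$ is the vertex of an orthant contained in $H\setminus\Lambda\subset F$. Hence $|B_s(x)\cap F|\ge cs^n$ if $B_{s/2}(x)$ meets $H\setminus\Lambda$. Otherwise $F\setminus B_\rho(x)$ is a competitor for every $\rho<s/2$. Minimality and the isoperimetric inequality then give $V'\ge cV^{d/n}$ a.e.\ for the positive function $V(\rho):=|B_\rho(x)\cap F|$, and we obtain the same bound. The complement of $F$ is treated in the same way. The last estimate in (a) follows from the relative isoperimetric inequality.

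The set $\Sigma\cap(Q'_{7L}\times\R)$ lies in $B_{CL}$. By (a) it meets at most $C(L/\rho)^d$ cubes of any grid of side $\rho\le2L$. Group the cubes of the given grid into dyadic blocks of side $2^js$, up to the first side not smaller than $L$. At the top level only a bounded number of blocks meet $B_{CL}$. To pass from one level to the next lower one, it is enough to say which of the $2^n$ children of each occupied block are occupied. This requires at most $C\sum_{j\ge0}(L/2^js)^d$ binary choices in total, which proves (b).

Finally, $\Psi$ vanishes on $Du$ outside $\Lambda$. By Jensen's inequality, $\int\Psi(\nabla u_s)\,dx\le2|Du|(\Lambda)\le CL^d$.
\end{proof}

\begin{lem}[Choice of the level]\label{l:level}
Let $L/b\in\N$ and $I\supset(-b/2,b/2)$. Then there is $t\in(-b/2,b/2)$ such that the cell minimisers with data $(L,I,t)$ satisfy $\delta\le\e(b)$.
\end{lem}

\begin{proof}
Let $A:=Q'_L\times(-b/2,b/2)$. Dividing $A$ into cubes of side $b$ we get $\Ex\,m_\om(\ell_\nu,A)\le bL^d(\varphi(\nu)+\e(b))$. Let $v$ be a competitor for $m_\om(\ell_\nu,A)$, extended by $\ell_\nu$ outside $A$. For a.e.\ $t\in(-b/2,b/2)$ the set $\{v>t\}$ is a competitor for the cell problem with data $(L,I,t)$, and it has no energy in $\Lambda\setminus A$. By the coarea formula, the integral over $t\in(-b/2,b/2)$ of the minimum values of these problems is at most $m_\om(\ell_\nu,A)$. We conclude by taking the expectation.
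\end{proof}

We shall use a version of the cell problem in which the boundary condition is penalised. Let $r\ge5\sqrt n$. The \emph{collar} of an open rectangle $U$ is $S_U:=\{x\in U:\dist(x,\partial U)<r\}$. For $w\in L^1(S_U)$ we set
\begin{equation}\label{M}
M_\om(w,U):=\inf_{v\in BV(U)}\Big\{E_\om(v,U)+2c_2|Dv|(S_U)+\frac{2c_2}{r}\int_{S_U}|v-w|\,dx\Big\},
\end{equation}
and $\oM(w,U):=\Ex\,M_\om(w,U)$. The deterministic functional $\oM(\cdot,U)$ is nonnegative and sublinear. It does not change if a constant is added to $w$, nor if $w$ and $U$ are translated by the same vector of $\Z^n$. Moreover,
\begin{equation}\label{Mlip}
|\oM(w_1,U)-\oM(w_2,U)|\le\frac{2c_2}{r}\int_{S_U}|w_1-w_2|\,dx.
\end{equation}
Let $\theta(x):=\min\{1,\frac2r(\dist(x,\R^n\setminus U)-\frac r4)^+\}$. Testing $m_\om$ with $\theta v+(1-\theta)\ell_\nu$ we obtain
\begin{equation}\label{mM}
\Ex\,m_\om(\ell_\nu,U)\le\oM(\ell_\nu,U)+c_2|S_U|.
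\end{equation}

The next lemma shows that, for a deterministic boundary condition, the homogenised energy is a lower bound for the mean energy at every scale.

\begin{lem}[Lower bound for deterministic data]\label{l:lower}
For every open rectangle $U$ and every $w\in BV(U)$,
\[
\varphi(Dw(U))\le\oM(w,U)+c_2|Dw|(S_U).
\]
\end{lem}

\begin{proof}
Let $\xi:=\int\theta\,dDw=-\int w\nabla\theta\,dx$. Since $|\xi-Dw(U)|\le|Dw|(S_U)$, it is enough to prove that $\varphi(\xi)\le\oM(w,U)$.

Fix $\om\in\Om$ and $\eta>0$. For $z\in\Z^n$ let $v^z$ be optimal for $M_{\tau_z\om}(w,U)$ up to $\eta$. The function $\tilde\theta:=\int_Y\theta(\cdot-y)\,dy$ has compact support in $U$. Consider the vector measures
\[
\mu^z:=D(\tilde\theta v^z)-\int_Y(w\nabla\theta)(\cdot-y)\,dy=\tilde\theta\,Dv^z+\int_Y\big(v^z-w(\cdot-y)\big)\nabla\theta(\cdot-y)\,dy.
\]
A segment of length at most $\sqrt n$ starting in $\supp\nabla\theta$ stays in $S_U$. Hence the $L^1$ norm of the last term is at most
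\[
\sup_{y\in Y}\int|\nabla\theta(x)|\,|v^z(x+y)-w(x)|\,dx\le\frac2r\Big(\int_{S_U}|v^z-w|\,dx+\sqrt n\,|Dv^z|(S_U)\Big).
\]
It follows that the energy of $\mu^z$ in the medium $\tau_z\om$, defined as in \eqref{energy} with $\mu^z$ in place of $Du$, is at most $M_{\tau_z\om}(w,U)+\eta$.

For $T$ large let $Z:=\{z\in\Z^n:U+z\subset\subset Q_T\}$ and $V:=\ell_\xi+\sum_{z\in Z}(\tilde\theta v^z)(\cdot-z)$. For every $x$ we have
\[
\xi=-\sum_{z\in\Z^n}\int_Y(w\nabla\theta)(x-z-y)\,dy.
\]
Therefore, in $Q_T$, the measure $DV$ differs from $\sum_{z\in Z}\mu^z(\cdot-z)$ by a bounded function, supported within a bounded distance from $\partial Q_T$. By sublinearity and $(g3)$, letting $\eta\to0+$, we get
\[
m_\om(\ell_\xi,Q_T)\le\sum_{z\in Z}M_{\tau_z\om}(w,U)+O(T^{n-1}),
\]
where the remainder does not depend on $\om$. We take the expectation, divide by $T^n$, and use \eqref{phi}.
\end{proof}

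\section{Estimate of the mesoscopic tilt}\label{s:tilt}

For $R\ge1$ we set
\[
r:=R/\lceil R^\alpha\rceil,\qquad\text{so that}\qquad\tfrac12R^{5/16}\le r\le R^{5/16}.
\]
We fix $R_0=R_0(n)$ such that $r\ge5\sqrt n$ for $R\ge R_0$. In this section the functional \eqref{M} is defined with this value of $r$.

Let $u$ be a cell minimiser with data $(L,I,t)$, and let $R_0\le R\le L$. For $y\in Q_R$ consider the grid of cubes of side $R$ which contains $Q_R(y)$, and subdivide each cube into \emph{cells} of side $r$. Let $\mathcal C_y$ be the interior of the union of the closed cells which meet $Q'_{L+4r}\times\R$. Let $\cU_y$ be the family of the nonempty intersections of $\mathcal C_y$ with the open cubes of side $R$. Each $U\in\cU_y$ is a rectangle made of cells, and its collar consists of the cells adjacent to $\partial U$.

We also introduce a threshold $\sigma\in(0,1)$. We write $\langle\cdot\rangle$ for the mean with respect to $(\om,y,\sigma)$, where $y$ and $\sigma$ are uniformly distributed and the three variables are independent. A given point lies in the collar of a cube of the grid with probability at most $Cr/R$. Since $u=\chi_H$ outside $\Lambda$, Lemma \ref{l:density} gives
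\begin{equation}\label{collars}
\sum_{U\in\cU_y}E_\om(u,U)\le E_\om(u,\Lambda)+CrL^{d-1},\qquad \Big\langle\sum_{U\in\cU_y}|Du|(S_U)\Big\rangle\le C\frac rR\,L^d.
\end{equation}

In the next proposition the deterministic functional $\oM$ is evaluated at the random function $u$. The estimate says that little energy is gained by adapting the traces on the grid to the realisation of the medium.

\begin{prop}\label{p:key}
For every cell minimiser and every $R_0\le R\le L$ we have
\begin{equation}\label{key}
\Big\langle\sum_{U\in\cU_y}\oM(u,U)\Big\rangle\le L^d\big(\varphi(\nu)+\delta+C\Delta(R)\big),
\end{equation}
where
\[
\Delta(R):=\frac rR+(\log R)^{1/2}\Big(\frac1{R^d}+\frac{\kappa(r)}{R\,r^{d-1}}\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
The proof consists of four steps.

\medskip
\noindent\emph{Step 1: Discretisation.} Let $a$ be the function equal to $1$ on the cells where the mean of $u$ exceeds $\sigma$, and to $0$ on the other cells. If $u$ has mean $\bar u$ on a cell $Q$, then by Poincar\'e's inequality
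\[
\int_0^1\!\!\int_Q|u-a|\,dx\,d\sigma=2r^n\bar u(1-\bar u)=\int_Q|u-\bar u|\,dx\le Cr|Du|(Q).
\]
Together with \eqref{collars}, this gives
\begin{equation}\label{u-a}
\Big\langle\sum_{U\in\cU_y}\frac1r\int_{S_U}|u-a|\,dx\Big\rangle\le C\frac rR\,L^d.
\end{equation}

Consider two cells in the collar of the same $U\in\cU_y$, with centres $x$ and $x+re_i$. We call this pair \emph{defective} if $i<n$ and $a$ takes different values on the two cells, or if $i=n$ and $a$ equals $1$ on the lower cell and $0$ on the upper one. Let $k_U$ be the number of defective pairs in $U$, and let $k:=\sum_Uk_U$.

The set of thresholds for which a given pair is defective has measure $|u_r(x+re_i)-u_r(x)|$ if $i<n$, and $(u_r(x+re_n)-u_r(x))^-$ if $i=n$. In both cases this is at most $\int_0^r\Psi(\nabla u_r(x+se_i))\,ds$ for a.e.\ $x$. If one of the two cells is adjacent to $\partial\mathcal C_y$, then $u=\chi_H$ on both, and the pair is not defective. Otherwise $x$ is the centre of a cell in the collar of a cube of side $R$. After averaging in $y$, these centres have constant density at most $C(r/R)r^{-n}$. Hence
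\begin{equation}\label{defects}
\langle k\rangle\le C\,\frac rR\,r^{-n}\,r\,L^d\kappa(r)=CL^d\frac{\kappa(r)}{R\,r^{d-1}}.
\end{equation}

\medskip
\noindent\emph{Step 2: Coding.} Fix $y$ and $\sigma$. We call $U\in\cU_y$ \emph{active} if it meets $\Sigma$. Let $X=X(\om)$ consist of the family of the active rectangles and of the restrictions of $a$ to their collars. We claim that the values of $X$ admit a prefix-free binary code whose length satisfies
\begin{equation}\label{length}
|X|\le C\big((L/R)^d+k\big)\log R.
\end{equation}
By Lemma \ref{l:density}(b) there are at most $C(L/R)^d$ active rectangles, and their family is specified by $C(L/R)^d$ bits.

Let $U$ be active. Since $d\ge2$, the cells of the collar which lie in a given horizontal layer are connected through common faces. Thus $a$ is determined on $S_U$ by the list of the defective pairs and by its values on the column of cells along one fixed vertical edge of $U$. Along this column the changes from $0$ to $1$ alternate with the changes from $1$ to $0$, and the latter are defective. So there are at most $2k_U+1$ changes. A position in $U$ is specified by $C\log R$ bits, and so is the length of each of the two lists. Hence $C(k_U+1)\log R$ bits suffice for $U$, and \eqref{length} follows.

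\medskip
\noindent\emph{Step 3: Concentration.} We keep $y$ and $\sigma$ fixed. Let $M^*_\om\ge M_\om$ be defined as in \eqref{M}, with the infimum restricted to the characteristic functions $v$ such that $|Dv|(U\cap B_s(x))\le C_1s^d$ for all $x$ and $s$. This class is compact in $L^1(U)$, so the infimum is attained. Given a value $\mathsf x$ of $X$, with rectangles $U$ and data $a_U$, we set
\[
Z_{\mathsf x}(\om):=\sum_UM^*_\om(a_U,U)\qquad\text{for every }\om\in\Om.
\]
By $(g4)$ this is a function of finitely many coordinates. Let $v_U$ be minimisers for a given $\om$. Using them as competitors, we see that a change of the single coordinate $\om_z$ increases $Z_{\mathsf x}$ by at most
\[
b_z:=c_2\sum_U|Dv_U|(U\cap B_{r_0}(z)).
\]
We have $b_z\le C$ and $\sum_zb_z\le C(L/R)^dR^d$. Hence $\sum_zb_z^2\le CL^d=:V$.

We use the following one-sided inequality \cite[Theorem 6.7]{BLM}. If $Z$ is a function of finitely many independent variables and $\sum_z(\sup_{\om_z}Z-Z)^2\le V$, then $P(\Ex Z-Z>s)\le\exp(-s^2/2V)$ for every $s>0$. By Kraft's inequality $\sum_{\mathsf x}e^{-|\mathsf x|}\le1$, and so
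\[
P\Big(\Ex Z_{\mathsf x}-Z_{\mathsf x}>\sqrt{2V(|\mathsf x|+s)}\ \text{ for some }\mathsf x\Big)\le e^{-s}\qquad\text{for every }s>0.
\]
Put $\overline Z_{\mathsf x}:=\Ex Z_{\mathsf x}$. It follows that $\Ex(\overline Z_X-Z_X)\le C\big(L^d(1+\Ex|X|)\big)^{1/2}$. We now average in $y$ and $\sigma$. By Jensen's inequality, \eqref{defects}, and \eqref{length},
\begin{equation}\label{conc}
\langle\overline Z_X-Z_X\rangle\le CL^d\Delta(R).
\end{equation}

\medskip
\noindent\emph{Step 4: Conclusion.} If $U$ is not active, then $u$ is constant in $U$ and $\oM(u,U)=0$. Hence \eqref{Mlip} gives
\[
\sum_{U\in\cU_y}\oM(u,U)\le\overline Z_X+\sum_{U\in\cU_y}\frac{2c_2}r\int_{S_U}|u-a|\,dx.
\]
By Lemma \ref{l:density}(a), $u$ is a competitor for each $M^*_\om(a,U)$, so that
\[
Z_X\le\sum_{U\in\cU_y}\Big(E_\om(u,U)+2c_2|Du|(S_U)+\frac{2c_2}r\int_{S_U}|u-a|\,dx\Big).
\]
These two inequalities, together with \eqref{collars}, \eqref{u-a}, and \eqref{conc}, prove \eqref{key}.
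\end{proof}

From now on the direction is round. In the next lemma Proposition \ref{p:key} is used twice: first at the scale of the cells, to shorten the code, and then at the scale $R$.

\begin{lem}\label{l:boot}
Let $\nu\in\cR_\lambda$, $A\ge1$, and $R_0\le R\le L$. If a cell minimiser satisfies $\delta\le AR^{-\alpha}$, then
\[
\Delta(R)\le CR^{-\alpha}\qquad\text{and}\qquad\kappa(R)\le CR^{-\alpha/2},
\]
where $C$ depends also on $A$.
\end{lem}

\begin{proof}
We first show that every cell minimiser satisfies
\begin{equation}\label{tilt}
\kappa(R)^2\le C\big(\delta^++\Delta(R)\big)\qquad\text{for every }R_0\le R\le L.
\end{equation}
For a.e.\ $y$ the measure $|Du|$ does not charge the faces of the grid. Let $\xi_U:=Du(U)$. Since $u-\chi_H$ has compact support in $\mathcal C_y$, the sum $\sum_U\xi_U$ equals $\nu$ times the area of the cross-section of $\mathcal C_y$, which is at least $L^d$. By \eqref{round} and Lemma \ref{l:lower},
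\[
\lambda\sum_U(|\xi_U|-\xi_U\cdot\nu)\le\sum_U\varphi(\xi_U)-L^d\varphi(\nu)\le\sum_U\big(\oM(u,U)+c_2|Du|(S_U)\big)-L^d\varphi(\nu).
\]
By \eqref{collars} and \eqref{key} the mean of the right-hand side is at most $L^d(\delta+C\Delta(R))$. Since $\sum_U|\xi_U|\le CL^d$, from \eqref{Psi} and the Cauchy--Schwarz inequality we get
\[
\Big\langle\sum_U\Psi(\xi_U)\Big\rangle\le CL^d\big(\delta^++\Delta(R)\big)^{1/2}.
\]
For each cube $Q$ of the grid, $Du(Q\setminus\mathcal C_y)$ is a nonnegative multiple of $\nu$. Thus $\sum_Q\Psi(Du(Q))\le\sum_U\Psi(\xi_U)$. The mean of the left-hand side with respect to $y$ is $\int\Psi(\nabla u_R)\,dx$, and \eqref{tilt} follows.

Since $\kappa\le C$ and $d\ge2$, we have $\Delta(s)\le Cs^{-1/2}$ for every $R_0\le s\le L$. By \eqref{tilt} and Lemma \ref{l:density}(c), $\kappa(s)^2\le C(\delta^++s^{-1/2})$ for every $1\le s\le L$. We take $s=r$. The hypothesis on $\delta$ gives $\kappa(r)\le Cr^{-1/4}$, and so
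\[
\frac{\kappa(r)}{R\,r^{d-1}}\le CR^{-1}r^{-5/4}\le CR^{-89/64}.
\]
As $89/128>\alpha$ and $d/2>\alpha$, we obtain $\Delta(R)\le CR^{-\alpha}$. A second application of \eqref{tilt} concludes the proof.
\end{proof}

To apply Lemma \ref{l:boot} at all scales up to $L$, we need an upper bound for the cell formula with the same exponent.

\begin{prop}\label{p:rate}
If $\nu\in\cR_\lambda$, then $\e(s)\le Cs^{-\alpha}$ for every $s\ge1$.
\end{prop}

\begin{proof}
Fix $R\ge R_0$ and choose $b\ge1$ such that $\e(b)\le R^{-\alpha}$. Let $I:=(-b/2,b/2)$ and let $L$ be a multiple of $b$, which will tend to $+\infty$. By Lemma \ref{l:level} there is a cell minimiser with $\delta\le R^{-\alpha}$. By Proposition \ref{p:key} and Lemma \ref{l:boot} we can fix a realisation of it, still denoted by $u$, such that
\[
R^{-n}\int_{Q_R}\sum_{U\in\cU_y}\oM(u,U)\,dy\le L^d\big(\varphi(\nu)+CR^{-\alpha}\big).
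\]
Let $Z:=\{z\in\Z^n:z'\in Q'_{L-2R},\ |z_n|\le b+2R\}$. For $y\in Z+Y$ the cube $Q_R(y)$ lies in $Q'_L\times\R$, so it is one of the rectangles associated with the grid to which it belongs. Since $\oM\ge0$, there is $y_0\in Y$ such that
\[
\sum_{z\in Z}\oM(u,Q_R(y_0+z))\le R^nL^d\big(\varphi(\nu)+CR^{-\alpha}\big).
\]
Let $Q:=Q_R(y_0)$ and $W:=L^{-d}\sum_{z\in Z}u(\cdot+z)$. By the translation invariance and the sublinearity of $\oM$,
\begin{equation}\label{MW}
\oM(W,Q)\le R^n\big(\varphi(\nu)+CR^{-\alpha}\big).
\end{equation}

We compare $W$ with $\widetilde W(x):=L^{-d}\int_{Z+Y}u(x+y)\,dy$. On every lattice translate of $Y$ which meets $Q$, the $L^1$ norm of $W-\widetilde W$ is at most $\sqrt n\,L^{-d}|Du|(B_{CL})\le C$. Hence
\[
\int_{S_Q}|W-\widetilde W|\,dx\le CrR^d.
\]
For $x\in Q$ the set $x+Z+Y$ contains $Q'_{L-6R}\times\overline I$ and is contained in $Q'_L\times\R$. For $b$ and $R$ fixed, Lemma \ref{l:density}(a) gives $|Du|(\Lambda\setminus(Q'_{L-6R}\times\overline I))=O(L^{d-1})$. Since $Du(\Lambda)=L^d\nu$, we obtain
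\[
\nabla\widetilde W(x)=L^{-d}Du(x+Z+Y)=\nu+O(1/L)\qquad\text{for a.e.\ }x\in Q.
\]
Thus, for $L$ large, $\widetilde W-\ell_\nu$ differs from a constant by at most $1$ in $Q$. By \eqref{Mlip}, \eqref{mM}, and \eqref{MW},
\[
\Ex\,m_\om(\ell_\nu,Q)\le R^n\big(\varphi(\nu)+CR^{-\alpha}\big)+CR^d+CrR^d\le R^n\big(\varphi(\nu)+CR^{-\alpha}\big).
\]
Every cube of side $R+2\sqrt n$ contains a lattice translate of $Q$. Extending the competitors by $\ell_\nu$ we get $\e(R+2\sqrt n)\le CR^{-\alpha}$. For bounded $s$ the statement is trivial.
\end{proof}

\section{Roughness of the cell minimisers}\label{s:rough}

We now show that a fixed fraction of the interface of a suitable cell minimiser is close to a graph which is $\beta$-H\"older continuous on large scales.

\begin{prop}\label{p:rough}
There is $L_0=L_0(n,c_1,c_2,r_0,\lambda)$ with the following property. For every $\nu\in\cR_\lambda$ and $L\ge L_0$ there are a number $t\in(-L/2,L/2)$, a cell minimiser $\chi_F$, and a jointly measurable random set $G\subset\R^n$ such that $\Ex|G|\ge cL^d$ and, for every $\om$:
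\begin{itemize}
\item[(a)] $G\subset\{x:x'\in Q'_{L/2},\ |x\cdot\nu-t|\le CL^\beta\}$, and every line parallel to $\nu$ meets $G$ in a set of length at most $1$;
\item[(b)] $|(x-y)\cdot\nu|\le C(1+|x-y|)^\beta$ for all $x,y\in G$;
\item[(c)] if $x\in G$, then $F$ is minimal in $B_{L/4}(x)$, $\dist(x,\Sigma_F)\le C$, and
\[
|(y-x)\cdot\nu|\le C(1+|y-x|)^{1-\gamma}\qquad\text{for every }y\in\Sigma_F.
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $I:=(-2L,2L)$. By Lemma \ref{l:level} with $b=L$ and by Proposition \ref{p:rate}, there is $t\in(-L/2,L/2)$ such that a cell minimiser $u=\chi_F$ with data $(L,I,t)$ satisfies $\delta\le CL^{-\alpha}$. By Lemmas \ref{l:boot} and \ref{l:density}(c),
\begin{equation}\label{kappa}
\kappa(s)\le Cs^{-\alpha/2}\qquad\text{for every }1\le s\le L.
\end{equation}
For $x'\in\R^d$ we define
\[
h(x'):=t+\int_\R(\chi_H-u)(x',x_n)\,dx_n,\qquad T(x'):=\operatorname{diam}\{x_n:(x',x_n)\in\Sigma\}.
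\]
The set in the definition of $T(x')$ is compact and nonempty. The function $u(x',\cdot)$ equals $0$ below it and $1$ above it. Hence $h(x')$ lies between its minimum and its maximum. Outside $\overline{Q'_L}$ we have $h=t$ and $T=0$.

\medskip
\noindent\emph{Step 1: Increments of $h$.} We claim that, for every $y'\in\R^d$,
\begin{equation}\label{besov}
\Ex\|h(\cdot+y')-h\|_{L^1}\le CL^d(1+|y'|)^{1-\alpha/2},\qquad \Ex\|h-t\|_{L^1}\le CL^{d+1-\alpha/2}.
\end{equation}
Let $h_s(x')$ be the mean of $h$ on $Q'_s(x')$. Then $\nabla h_s=-\int_\R\nabla'u_s\,dx_n$, so \eqref{kappa} gives $\Ex\|\nabla h_s\|_{L^1}\le CL^ds^{-\alpha/2}$ for $1\le s\le L$. We have $\|h-h_1\|_{L^1}\le C|Dh|(\R^d)\le CL^d$. Moreover, $h_{2s}$ is the mean of $2^d$ translates of $h_s$ by vectors of length at most $Cs$. Hence $\|h_{2s}-h_s\|_{L^1}\le Cs\|\nabla h_s\|_{L^1}$. Summing over dyadic scales we get
\[
\Ex\|h-h_s\|_{L^1}\le CL^ds^{1-\alpha/2}\qquad\text{for }s=2^j\le L.
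\]
For $|y'|\le L$ the first estimate in \eqref{besov} follows from
\[
\|h(\cdot+y')-h\|_{L^1}\le2\|h-h_s\|_{L^1}+|y'|\,\|\nabla h_s\|_{L^1},
\]
with $s$ comparable to $1+|y'|$. For $y'=Le_1$ the supports of $h-t$ and of its translate overlap in a null set, which gives the second estimate. In turn, the second estimate implies the first for $|y'|>L$.

\medskip
\noindent\emph{Step 2: Overhangs.} We claim that
\begin{equation}\label{over}
\Ex\int_{\R^d}T^{1/8}\,dx'\le CL^d.
\end{equation}
Let $1\le s\le L$. By Lemma \ref{l:density}(a) there is $c_0>0$ such that $2c_0\le u_s\le1-2c_0$ on $\Sigma$. Suppose that $\int_\R(\partial_nu_s)^-(x',x_n)\,dx_n\le c_0$. Then $c_0\le u_s\le1-c_0$ on the whole segment which joins the lowest and the highest point of $\Sigma$ above $x'$. On this segment $|u-u_s|\ge c_0$, so that $c_0T(x')\le\int_\R|u-u_s|\,dx_n$. Since $\int_{Q'_L\times\R}|u-u_s|\,dx\le CsL^d$, Markov's inequality and \eqref{kappa} give
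\[
\Ex|\{T>s^2\}|\le CL^d\big(\kappa(s)+s^{-1}\big)\le CL^ds^{-1/3}.
\]
As $T\le4L$, this yields $\Ex|\{T>s\}|\le CL^ds^{-1/6}$ for all $s\ge1$, and \eqref{over} follows.

\medskip
\noindent\emph{Step 3: Definition of $G$.} For $x'\in Q'_{L/2}$ let
\[
J(x'):=T(x')^{1/8}+\frac{|h(x')-t|}{L^\beta}+\sum_{s=1,2,4,\dots}\frac1{s^d}\int_{B'_s(x')}\Big(\frac{|h(z')-h(x')|}{s^\beta}+\frac{T(z')^{1/8}}{s^{1/16}}\Big)dz'.
\]
Since $\beta>1-\alpha/2$, from \eqref{besov} and \eqref{over} we get $\Ex\int_{Q'_{L/2}}J\,dx'\le CL^d$. We fix a constant $K$ so large that $\Ex|\{J\le K\}|\ge\frac12|Q'_{L/2}|$, and we set
\[
G:=\{x:x'\in Q'_{L/2},\ J(x')\le K,\ |x_n-h(x')|\le\tfrac12\}.
\]
Then $\Ex|G|\ge cL^d$ and (a) holds.

Let $x,y\in G$, and let $s$ be the smallest power of two with $s\ge2|x-y|+1$. The ball $B'_{s/2}(x')$ is contained in $B'_s(x')\cap B'_s(y')$. Averaging over this ball the inequality
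\[
|h(x')-h(y')|\le|h(z')-h(x')|+|h(z')-h(y')|
\]
we get $|h(x')-h(y')|\le CKs^\beta$. This proves (b).

\medskip
\noindent\emph{Step 4: Proof of {\rm(c)}.} Let $x\in G$. By (a), $B_{L/4}(x)\subset\Lambda$ if $L_0$ is large enough, so $F$ is minimal in this ball. Moreover, $\dist(x,\Sigma)\le T(x')+1\le K^8+1$.

Let $y\in\Sigma$, let $s$ be defined from $x$ and $y$ as in Step 3, and let $\rho:=\frac12|y_n-h(x')|\le s/4$. We have to show that $\rho\le Cs^{1-\gamma}$, so we may assume that $\rho\ge2s^{3/4}$. Suppose that $y_n>h(x')$, the other case being symmetric. By Lemma \ref{l:density}(a), $|B_\rho(y)\setminus F|\ge c\rho^n$. Hence the projection of $B_\rho(y)\setminus F$ on $\R^d$ is a subset of $B'_s(x')$ of measure at least $c\rho^d$. If $z'$ belongs to this projection, then the highest point of $\Sigma$ above $z'$ has height at least $h(x')+\rho$. Therefore
\[
|h(z')-h(x')|\ge s^{3/4}\qquad\text{or}\qquad T(z')\ge s^{3/4}.
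\]
Since $J(x')\le K$, the set of these points has measure at most
\[
Ks^d\big(s^{\beta-3/4}+s^{1/16-3/32}\big)\le2Ks^{d-1/32}.
\]
We conclude that $\rho^d\le Cs^{d-1/32}$, which is the required bound.
\end{proof}

\section{Existence of entire minimisers}\label{s:exist}

Fix $\lambda>0$ and an integer $L\ge L_0$. For $\nu\in\cR_\lambda$ let $t_\nu$, $F_\nu$, and $G_\nu$ be given by Proposition \ref{p:rough}. For $z\in Z_L:=\Z^n\cap B_L$ we set
\[
F_{\nu,z}(\om):=z+F_\nu(\tau_z\om),\qquad G_{\nu,z}(\om):=z+G_\nu(\tau_z\om).
\]
By $(g3)$ these sets satisfy (b) and (c) of Proposition \ref{p:rough} in the medium $\om$. All the sets $G_{\nu,z}$ lie in a deterministic ball $B=B_{CL}$. For $s>0$ we define the truncated kernel
\[
k^L_s(\nu,\tilde\nu):=\max\{|\nu-\tilde\nu|,L^{\beta-1}\}^{-s}.
\]
The next estimate is deterministic. In particular it requires no independence between different minimisers.

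\begin{lem}[Overlap estimate]\label{l:overlap}
For every $\om\in\Om$ and all $\nu,\tilde\nu\in\cR_\lambda$ with $|\nu-\tilde\nu|\le1$,
\[
\frac1{(\#Z_L)^2}\sum_{z,\tilde z\in Z_L}|G_{\nu,z}\cap G_{\tilde\nu,\tilde z}|\le CL^{n-2}\,k^L_p(\nu,\tilde\nu).
\]
\end{lem}

\begin{proof}
Let $\vartheta:=|\nu-\tilde\nu|$. If the two sets have a common point, then Proposition \ref{p:rough}(a) gives
\[
|z\cdot\nu+t_\nu-\tilde z\cdot\tilde\nu-t_{\tilde\nu}|\le C(\vartheta L+L^\beta).
\]
For each $z$ this confines $\tilde z$ to a slab. Hence the proportion of pairs with nonempty intersection is at most $C(\vartheta+L^{\beta-1})$.

If $\vartheta\le L^{\beta-1}$, we use $|G_{\nu,z}|\le L^{n-1}$. The mean overlap is then at most $CL^{n-2+\beta}$, and $L^\beta=k_p^L(\nu,\tilde\nu)$.

If $\vartheta>L^{\beta-1}$, we slice by the two-dimensional planes parallel to $\nu$ and $\tilde\nu$. Let $x$ and $y$ be points of $G_{\nu,z}\cap G_{\tilde\nu,\tilde z}$ in the same plane. By Proposition \ref{p:rough}(b),
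\[
c\,\vartheta\,|x-y|\le|(x-y)\cdot\nu|+|(x-y)\cdot\tilde\nu|\le C(1+|x-y|)^\beta.
\]
Thus each slice of the intersection has diameter at most $C\vartheta^{-1/(1-\beta)}$. It meets each line parallel to $\nu$ in a set of length at most $1$, so its area satisfies the same bound. By Fubini's theorem,
\[
|G_{\nu,z}\cap G_{\tilde\nu,\tilde z}|\le CL^{n-2}\vartheta^{-1/(1-\beta)}.
\]
Multiplying by the proportion $C\vartheta$ we obtain $CL^{n-2}\vartheta^{-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sphere has a countable base and the Hausdorff dimension is countably stable. It is therefore enough to fix an open set $O$ and a number $s>0$ with $s+p<\dim(\cR\cap O)$, and to prove that $\dim(\cN(\om)\cap O)\ge s$ almost surely.

There are $\lambda>0$ and a compact set $\Gamma\subset\cR_\lambda\cap O$, of diameter at most $1$, with $\dim\Gamma>s+p$. By Frostman's lemma \cite[Chapter 8]{Mat} there is a probability measure $\pi$ on $\Gamma$ with
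\[
\iint|\nu-\tilde\nu|^{-s-p}\,d\pi(\nu)\,d\pi(\tilde\nu)<+\infty.
\]
In the rest of the proof the constants may depend also on $s$ and $\pi$. Let $\pi_L$ be obtained by moving each point of $\Gamma$ to a nearest point of a finite $\frac1L$-net of $\Gamma$. Then
\begin{equation}\label{frost}
\iint k^L_{s+p}\,d\pi_L\,d\pi_L\le C.
\end{equation}

\medskip
\noindent\emph{Step 1: Many interfaces pass near a given point.} For $x\in B$ we define a random measure on $\Gamma$, and its energy, by
\[
\rho_x(d\nu):=\frac L{\#Z_L}\sum_{z\in Z_L}\chi_{G_{\nu,z}}(x)\,\pi_L(d\nu),\qquad \mathcal I(\rho_x):=\iint k^L_s\,d\rho_x\,d\rho_x.
\]
Since $\Ex|G_{\nu,z}|\ge cL^{n-1}$, we have $\Ex\int_B\rho_x(\Gamma)\,dx\ge cL^n$. By Lemma \ref{l:overlap} and \eqref{frost},
\[
\int_B\rho_x(\Gamma)^2\,dx\le\int_B\mathcal I(\rho_x)\,dx\le CL^2L^{n-2}\iint k^L_s\,k^L_p\,d\pi_L\,d\pi_L\le CL^n.
\]
Let $x$ be uniformly distributed in $B$, independently of $\om$. By the Paley--Zygmund and Markov inequalities, we have $\rho_x(\Gamma)\ge c$ and $\mathcal I(\rho_x)\le C$ with probability at least $c_*>0$, where $c_*$ does not depend on $L$. Hence the same is true for some deterministic point $x$. We translate this point into $Y$ by a vector of $\Z^n$, and we normalise $\rho_x$.

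For $L$ large we obtain in this way an event $\Om_L$, with $P(\Om_L)\ge c_*$, on which the following holds. There is a finitely supported probability measure $\rho^L$ on $\Gamma$ such that
\begin{equation}\label{rhoL}
\iint k^L_s\,d\rho^L\,d\rho^L\le C.
\end{equation}
Moreover, for every $\nu\in\supp\rho^L$ there is a set $F$, minimal in $B_{L/5}$, which satisfies the estimates of Lemma \ref{l:density}(a) and
\begin{equation}\label{FL}
\Sigma_F\cap B_C\ne\emptyset,\qquad|y\cdot\nu|\le C(1+|y|)^{1-\gamma}\quad\text{for every }y\in\Sigma_F.
\end{equation}

\medskip
\noindent\emph{Step 2: Passage to the limit.} The event $\Om_\infty:=\limsup_L\Om_L$ has probability at least $c_*$. Fix $\om\in\Om_\infty$. Along a sequence of values of $L$ with $\om\in\Om_L$, the measures $\rho^L$ converge weakly to a probability measure $\rho$ on $\Gamma$. By \eqref{rhoL} and monotone convergence, $\iint|\nu-\tilde\nu|^{-s}\,d\rho\,d\rho\le C$. Hence $\dim\supp\rho\ge s$.

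We claim that $\supp\rho\subset\cN(\om)$. Let $\nu\in\supp\rho$. Choose $\nu_L\in\supp\rho^L$ with $\nu_L\to\nu$, and let $F_L$ be the corresponding sets. Their perimeters are locally bounded, so a subsequence converges locally in measure to a set $F$ of locally finite perimeter. By \eqref{FL} and the density estimates, both $F$ and its complement have positive measure, so $\Sigma_F\ne\emptyset$. Every point of $\Sigma_F$ is a limit of points of $\Sigma_{F_L}$. Hence \eqref{FL} gives \eqref{flat}.

It remains to prove minimality. Let $F'$ be a set of locally finite perimeter with $F\triangle F'\subset\subset B_{R_1}$. Passing to a further subsequence, we can choose $R>R_1$ such that none of the measures $|D\chi_{F_L}|$ and $|D\chi_F|$ charges $\partial B_R$, and such that the traces satisfy
\[
\eta_L:=\int_{\partial B_R}|\chi_{F_L}-\chi_F|\,d\mathcal H^{n-1}\to0.
\]
We compare $F_L$ with $(F'\cap B_R)\cup(F_L\setminus B_R)$. For $L$ large this gives
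\[
E_\om(\chi_{F_L},B_R)\le E_\om(\chi_{F'},B_R)+c_2\eta_L.
\]
By lower semicontinuity $E_\om(\chi_F,B_R)\le E_\om(\chi_{F'},B_R)$. Thus $F$ is an entire minimiser, and the claim is proved.

\medskip
\noindent\emph{Step 3: Ergodicity.} We have shown that $\dim(\cN(\om)\cap O)\ge s$ for every $\om\in\Om_\infty$. Since $\cN(\tau_z\om)=\cN(\om)$, the same is true on $\bigcup_{z\in\Z^n}\tau_z\Om_\infty$. This event is invariant and has positive probability, hence it has probability one. This proves \eqref{dimension}.

If $\mathcal H^{n-1}(\cR)>0$, then $\dim\cN(\om)\ge n-1-\frac{33}{17}>0$ almost surely. Thus $\cN(\om)$ is uncountable, and each entire minimiser accounts for at most two of its elements.
\end{proof}

\section{Isotropic and Poissonian media}\label{s:ex}

The next proposition adapts to interfaces the shear argument which Bakhtin and Dow \cite{BD} used for paths.

\begin{prop}\label{p:poisson}
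Let $g$ be as in Theorem \ref{examples}{\rm(b)}. Then $\varphi$ is of class $C^{1,1}$ away from the origin, and $\mathcal H^{n-1}(\cR)>0$.
\end{prop}

\begin{proof}
Here the constants depend also on $\psi$, $\Phi$, and the intensity of $\Pi$. Let $\nu$ and $e$ be orthogonal unit vectors. For $|s|\le1$ let $A_sx:=x-s(x\cdot e)\nu$ and
\[
g_s(\om,x,\xi):=\Phi\big(\sigma_s(x),A_s^{-T}\xi\big),\qquad\sigma_s(x):=\sum_{y\in\Pi}\psi(A_s(x-y)).
\]
The integrand $g_s$ is admissible, and we denote its energy by $E^s_\om$. It is obtained from the medium generated by $A_s\Pi$ through the change of variables $A_s$. Since $\det A_s=1$, the process $A_s\Pi$ has the same law as $\Pi$. By \eqref{phi}, the surface tension of $g_s$ in the direction $\nu$ is therefore $\varphi(A_s^{-T}\nu)=\varphi(\nu+se)$.

Let $N(x)$ be the number of points of $\Pi$ in $B_C(x)$, with $C$ large. A nonnegative function in $C^2_c(\R^n)$ satisfies $|\nabla\psi|^2\le C\psi$. Hence
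\[
|\partial_s\sigma_s|+|\partial_s^2\sigma_s|\le CN,\qqu|\partial_s\sigma_s|^2\le CN\sigma_s.
\]
Since $\partial_\sigma^2\Phi$ vanishes for large $\sigma$, we deduce that
\begin{equation}\label{second}
g_s+g_{-s}-2g\le Cs^2(1+N(x))|\xi|.
\end{equation}

Let $u$ be a cell minimiser for $g$ with $\delta\le\e(L)$, as in Lemma \ref{l:level}. We apply Lemma \ref{l:lower} to $g_s$, with $w=\chi_H$, $r=5\sqrt n$, and $U$ obtained by adding a margin $2r$ to $\Lambda$. Using $u$ as a competitor in \eqref{M} we get
\begin{equation}\label{shear}
L^d\varphi(\nu+se)\le\Ex\,E^s_\om(u,\Lambda)+CL^{d-1}.
\end{equation}
By Lemma \ref{l:density}, the set $\Sigma\cap\Lambda$ meets at most $CL^d$ cubes of a unit grid, the family of these cubes takes at most $\exp(CL^d)$ values, and each cube has $|Du|$-measure at most $C$. For each fixed family, the sum over its cubes of the suprema of $N$ is at most $C$ times a Poisson variable of mean $CL^d$. By the exponential moment of the Poisson law, the maximum of $\exp(CL^d)$ such variables has expectation at most $CL^d$. Thus
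\[
\Ex\int_\Lambda(1+N)\,d|Du|\le CL^d.
\]
We add the inequalities \eqref{shear} for $s$ and $-s$, use \eqref{second}, and let $L\to+\infty$. This gives
\[
\varphi(\nu+se)+\varphi(\nu-se)-2\varphi(\nu)\le Cs^2.
\]
By convexity and homogeneity, $\varphi$ is of class $C^{1,1}$ away from the origin.

The Lipschitz map $\nabla\varphi$ sends $\Sph^{n-1}$ onto the boundary of the Wulff shape, which has positive $\mathcal H^{n-1}$-measure. By the area formula, the tangential Jacobian of $\nabla\varphi$ is nonzero on a set of positive measure. At these points the Hessian of $\varphi$ is positive definite on $\nu^\perp$, and we conclude by Remark \ref{r:round}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
In case (a), formula \eqref{phi} shows that $\varphi$ is a multiple of the Euclidean norm, so that $\cR=\Sph^{n-1}$. In case (b) we have $\mathcal H^{n-1}(\cR)>0$ by Proposition \ref{p:poisson}. In both cases the conclusion follows from Theorem \ref{main}.
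\end{proof}

\section*{Appendix. Measurability}

Let $A$ be a bounded open set with Lipschitz boundary. We endow $BV(A)$ with the topology of $L^1(A)$, for which it is $\sigma$-compact. For every Borel set $A'\subset A$, the map $(\om,v)\mapsto E_\om(v,A')$ is Borel.

To see this, let $f\in C_c(A\times\Sph^{n-1})$. By Reshetnyak's continuity theorem, $\int_Af(x,dDv/d|Dv|)\,d|Dv|$ is the limit of the same integral computed on the mollifications of $v$. It is therefore a pointwise limit of continuous functions of $v$. The functional Monotone Class Theorem extends the measurability to all bounded Borel functions of $(\om,x,\nu)$, as in the Appendix of \cite{CDMSZ}. Further parameters, such as the level $t$, the position of a rectangle, or the datum $w$, can be included with $\om$.

Each minimum problem in this paper concerns a jointly Borel functional which is lower semicontinuous in $v$, on a $\sigma$-compact set of competitors. For the cell problems on the closed box $\Lambda$, one works in a larger open box, which only adds a term independent of the competitor. In this situation the infimum is a Borel function of the parameters, and wherever it is attained a minimiser can be selected in a Borel way \cite[Corollary 1]{BP}. This gives the measurability of $m_\om$, $M_\om$, and $M^*_\om$, and the existence of cell minimisers.

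Finally, the random closed set $\Sigma$ is measurable, because it meets an open set exactly when that set has positive $|Du|$-measure. It follows that the functions $h$, $T$, and $J$ of Section \ref{s:rough} are jointly measurable in $(\om,x')$. No measurability with respect to $\nu$ is needed, since the measures $\pi_L$ have finite support.

\end{document}
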